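\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{q}{Question}

\newcommand{\p}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}

\begin{document}

\title{Injections of braid groups and mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq 4$ and arbitrary $m$, we prove that every injection of braid groups $B_n\to B_m$ is a cabling of copies of the identity and its mirror image, and that every other homomorphism is cyclic or factors through $B_4\to B_3$. We then show that injections of mapping class groups need not be geometric: the pure mapping class group of the twice-punctured torus has an irreducible injection that cannot be obtained by any sequence of covering constructions. Finally, we prove that a complex analytic form of geometricity always holds in complexity at least two: on a suitable subsurface, each injection is induced by a holomorphic or antiholomorphic map of Teichm\"uller spaces.
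\end{abstract}

\maketitle

\section{Introduction}

We regard the braid group $B_n$ as the mapping class group of a disk $D_n$ with $n$ punctures. We write $H_e$ for the half-twist about an arc $e$ joining two punctures, $z$ for the twist about the boundary, and $Z=\langle z\rangle$ for the center. Bell and Margalit \cite{BM} showed that an injection of $B_n$ into $B_n$ or $B_{n+1}$ comes from an embedding of disks. They asked whether every injection $B_n\to B_m$ is geometric, and they recorded a question of Farb and Margalit: is every injection of mapping class groups geometric? We take up both questions, with no bound on the size of the target.

Let $D_n^\circ$ be the interior of $D_n$ with the punctures deleted. A \emph{cabling} is an embedding $h:D_n^\circ\to D_m$ of the following kind. Its image is the interior of a disk (the \emph{outer disk}) minus $n$ disjoint smaller disks (the \emph{cables}), and the cables correspond to the punctures of $D_n$. Each cable contains a puncture of $D_m$, and each puncture in the outer disk lies in a cable. We allow $h$ to reverse orientation.

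Let $N<B_n$ be the normal subgroup generated by the elements $H_eH_f^{-1}$ with $e$ and $f$ disjoint. For $n\geq5$ this is the commutator subgroup $B_n'$. For $n=4$ it is the kernel of the exceptional map $B_4\to B_3$.

\begin{mthm}\label{main1}
Let $n\geq4$, and let $\rho:B_n\to B_m$ be an injection, or more generally any homomorphism with $\rho(N)\neq1$. There are cablings $h_1,\dots,h_r$, with $r\geq1$ and with disjoint outer disks, so that $\rho(N)$ is supported in the outer disks and
\[ \rho(g)\circ h_i\simeq h_{\pi_g(i)}\circ g \]
for all $g\in B_n$ and all $i$. Here $\pi_g$ is a permutation and $\simeq$ denotes isotopy. The same holds for homomorphisms defined only on $B_n'$.
\end{mthm}

So, apart from permuting the outer disks, a half-twist acts in each of them by a half-twist of two cables. Away from the outer disks the action factors through $B_n/N$; for $n\geq5$ it is a ``constant term'' in the language of \cite{BM}. The theorem does not say how the strands inside a cable are braided, and so it is not a list of all homomorphisms. It does determine their kernels.

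\begin{cor}\label{inj}
For $n\geq5$, each homomorphism $B_n\to B_m$ is injective or has cyclic image. Each homomorphism $B_4\to B_m$ is injective or factors through $B_4\to B_3$.
\end{cor}

A homomorphism to a mapping class group is \emph{irreducible} if its image preserves no nonempty multicurve.

\begin{cor}\label{irr}
Let $n\geq4$, and let $\rho:B_n\to B_m$ be irreducible with $\rho(N)\neq1$. Then $m=n$, and there are a homeomorphism $h$, a sign $\epsilon$, and an integer $t$ with $\rho(H_e)=H_{h(e)}^{\epsilon}z^t$ for all $e$.
\end{cor}

Castel \cite{Ca} classified the homomorphisms $B_n\to B_{n+1}$ for $n\geq6$. Chen, Kordek, and Margalit \cite{CKM} treated $n\geq5$, $m\leq2n$, and also $n=m=4$. For maps $B_n'\to B_n$ see Kordek--Margalit \cite{KM} and Orevkov \cite{Or}. The closest earlier result is due to De Pool, Huxford, Minahan, and Schillewaert \cite{DHMS}, who proved Corollary~\ref{irr} for $n\geq5$. They use the connectivity of the commuting graph of the standard generators, which fails for $n=4$, and they leave the reducible case as a problem. We share with them the idea of following a largest reducing curve, but we do not use their theorem.

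We turn to the question of Farb and Margalit. Let $S_{g,p}$ be the surface of genus $g$ with $p$ punctures, and let $\xi=3g-3+p$ be its complexity. If $\xi=1$ the mapping class group is virtually free, so the question has content only for $\xi\geq2$. Here ``geometric'' must allow for covering spaces, as the examples of Aramayona, Leininger, and Souto show \cite{ALS}. We say that a homomorphism is \emph{induced by coverings} if, on a finite index subgroup, it is obtained from the identity by repeatedly lifting to covers, filling in punctures, dividing by finite symmetry groups, and restricting to subsurfaces (see Section~\ref{exotic}).

\begin{mthm}\label{main2}
There is an irreducible injection
\[ B_4/Z\cong\PMod(S_{1,2})\longrightarrow\Mod(S_{1,14}) \]
that is not induced by coverings. There is also such an injection from a finite index subgroup of $B_4/Z$ into $B_{11}/Z$.
\end{mthm}

The first map has a one-line description: given an elliptic curve and a point $w\neq0$, mark the origin, the four halves of $w$, and the nine thirds of $w$. Kent and Leininger \cite{KL} used a related device, marking a point of a torus along with its image under an affine map, to build atoroidal surface bundles.

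We have no such example with $\xi>2$. In particular we do not contradict the expectation that homomorphisms are geometric in large genus, which is known for targets of bounded size by work of Aramayona--Souto \cite{AS} and De Pool \cite{DP}. Our examples do come from holomorphic maps, and the last main theorem says that this is forced. Write $\T(S)$ for Teichm\"uller space.

\begin{mthm}\label{main3}
Let $\xi(S)\geq2$, let $\Gamma<\Mod(S)$ have finite index, and let $\rho:\Gamma\to\Mod(S')$ be injective. There is a finite index subgroup $\Gamma_0<\Gamma$ preserving an essential subsurface $\Sigma\subset S'$ so that $\Gamma_0\to\Mod(\Sigma)$ is injective and is induced by a holomorphic or antiholomorphic map
\[ \T(S)\longrightarrow\T(\Sigma). \]
If $\rho$ is irreducible, we may take $\Gamma_0=\Gamma$ and $\Sigma=S'$.
\end{mthm}

This follows from a dichotomy for arbitrary quasi-projective groups (Theorem~\ref{dichotomy}), modeled on the theorem of Corlette and Simpson for $\mathrm{SL}_2$ \cite{CS}. The analytic input is the rigidity theorem of Daskalopoulos and Mese \cite{DM}. Our contribution is to deal with its two hypotheses, finite energy and rank at least three.

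The fact behind Main Theorem~\ref{main1} is planar. If a braid is supported on disks with at most $k$ punctures each, then there is only one way for it to move a disk with $k$ punctures off itself (Proposition~\ref{displace}).

\p{Outline.} In Section~\ref{cors} we derive the two corollaries. Section~\ref{background} collects what we need from Thurston's theory, and Section~\ref{disks} contains the planar argument. We prove Main Theorem~\ref{main1} in Section~\ref{braids}, in three steps:
\begin{itemize}
\item Step 1: Any four strands give rise to a cabling.
\item Step 2: These fit together into a cabling of all $n$ strands.
\item Step 3: Each outermost piece on which $N$ acts is a cabling.
\end{itemize}
Sections~\ref{exotic} and~\ref{holo} prove Main Theorems~\ref{main2} and~\ref{main3}; they do not depend on Sections~\ref{disks} and~\ref{braids}. Section~\ref{questions} lists some open problems.

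\section{Homomorphisms of $B_n$ are usually injective}\label{cors}

In this section we take Main Theorem~\ref{main1} for granted.

\begin{proof}[Proof of Corollary~\ref{inj}]
Suppose that $\rho(N)\neq1$ and $\rho(g)=1$. Then $h_1\simeq h_1\circ g$, so $g$ acts trivially on $D_n^\circ$ and $g\in Z$. The group $B_n$ is generated by two roots of $z$, namely $\sigma_1\sigma_2\cdots\sigma_{n-1}$ and $\sigma_1^2\sigma_2\cdots\sigma_{n-1}$. If $g\neq1$, then both have trivial image because $B_m$ is torsion free. So $g=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{irr}]
The essential curves among the boundaries of the outer disks and cables form an invariant multicurve, which must be empty. Hence $r=1$, the outer disk is $D_m$, and each cable has one puncture. So $m=n$ and $h_1$ is isotopic to a homeomorphism $h$. It follows that $\rho(H_e)$ and $hH_eh^{-1}$ differ by a power of $z$. The power does not depend on $e$, since the half-twists form one conjugacy class.
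\end{proof}

\section{Background}\label{background}

Our references for this section are \cite{BLM,FM,Iv}. Surfaces are oriented and of finite type, and mapping classes are composed from right to left.

\p{Subdisks.} A \emph{subdisk} of $D_m$ is a disk whose boundary avoids the punctures, taken up to isotopy. Its \emph{size} $|A|$ is the number of punctures it contains. It is \emph{proper} if $2\leq|A|<m$, and we identify proper subdisks with their boundary curves. Two subdisks \emph{cross} if their boundaries have positive geometric intersection number. Two subdisks of the same size that do not cross are equal or disjoint.

\p{Collapsing and restricting.} If a braid $g$ permutes a family $\cC$ of disjoint subdisks, then shrinking each of them to a puncture gives a braid $g/\cC$. This braid is trivial exactly when $g$ is supported in the disks of $\cC$. If $g$ preserves a subdisk $A$, then erasing the punctures outside $A$ gives a braid $g|A\in B_{|A|}$. Both operations are homomorphisms.

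\p{Chords.} A \emph{chord} of a subdisk $A$ is a properly embedded arc with punctures of $A$ on both sides, up to isotopy fixing its endpoints. A braid supported on disjoint proper subdisks of $D_m$ fixes a chord of $D_m$. A pseudo-Anosov braid fixes no chord, and neither does a nontrivial periodic braid. We also note that a periodic braid with exponent sum zero is trivial.

\p{Canonical reduction systems.} For a mapping class $g$, let $R(g)$ be the set of curves $c$ such that $c$ has finite $g$-orbit and each curve crossing $c$ has infinite $g$-orbit. It is the smallest invariant multicurve on whose complementary pieces a power of $g$ is trivial or pseudo-Anosov. It is unchanged by taking nonzero powers of $g$.

\begin{fact}\label{commute}
If $f$ and $g$ commute, then $R(f)\cup R(g)$ is a multicurve containing $R(fg)$.
\end{fact}

Indeed, $f$ permutes $R(g)$, so the union is a multicurve. On each complementary piece, powers of $f$ and $g$ are trivial or pseudo-Anosov and commute, so the same is true of a power of $fg$.

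For a subgroup $G$, let $R(G)$ be the set of curves that have finite $G$-orbit and lie in $R(g)$ for some $g\in G$. No two of these cross, so $R(G)$ is a multicurve. It is invariant under the normalizer of $G$.

\p{Sufficiently large groups.} A subgroup of a mapping class group is \emph{sufficiently large} if it contains two independent pseudo-Anosov elements. Such a group fixes no projective measured lamination. An irreducible subgroup is either virtually cyclic or sufficiently large, and an infinite normal subgroup of a sufficiently large group is sufficiently large \cite{Iv}.

\begin{fact}\label{centralizer}
Let $n\geq4$. A homeomorphism of $D_n^\circ$ that commutes up to isotopy with each element of $N$ is isotopic to the identity.
\end{fact}

Such a homeomorphism fixes the attracting laminations of the pseudo-Anosov elements of $N$. These are dense because $N$ is normal, and so it fixes all curves.

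\p{Support disks.} For $g\in B_m$, let $\cC$ be the set of outermost disks of $R(g)$, and put $\hat g=g/\cC$. This braid is periodic or pseudo-Anosov. If $\hat g=1$, the \emph{support disks} of $g$ are the elements of $\cC$. If $\hat g\neq1$, the only support disk is $D_m$. In both cases $g$ is the product of the braids $g|A$, where $A$ runs over the support disks.

\begin{lem}\label{chord}
If $A$ is a support disk of $g$, then $g|A$ fixes no chord of $A$.
\end{lem}

\begin{proof}
If it did, then $g|A$ would be supported on two disjoint subdisks $A_1,A_2$ containing all punctures of $A$. Suppose $A\neq D_m$. Then $g$ fixes a curve surrounding $A_1$ and one support disk or unmoved puncture outside $A$. This curve crosses $A$, which is impossible since $A\in R(g)$. Suppose $A=D_m$. Then $R(g)$ lies in $A_1\cup A_2$, so the chord descends to a chord fixed by $\hat g$. This is impossible since $\hat g\neq1$.
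\end{proof}

\section{Displaced disks}\label{disks}

Place four punctures at the corners of a square. A positive half-twist along the top side, together with a negative half-twist along the bottom side, carries one vertical side to the other. We show that this is the only way for a braid with small support disks to displace a disk.

\begin{prop}\label{displace}
Let $g\in B_m$ be a braid whose support disks have size at most $k$, where $k\geq2$. Let $D$ be a subdisk of size $k$ that is disjoint from $g(D)$. Then $D\cup g(D)$ meets exactly two support disks $A$ and $A'$. Both have size $k$, and each of them meets each of $D$ and $g(D)$ in a single disk with $k/2$ punctures. When these four disks are collapsed, $g|A$ and $g|A'$ become half-twists of opposite signs.
\end{prop}

\begin{proof}
Put $D'=g(D)$. Since $2k\leq m$, the support disks are proper. Choose a hyperbolic metric and make the boundaries of $D$, $D'$, and the support disks geodesic. Let $X$ be the closure of the complement of the support disks. Start with a representative of $g$ that is the identity on $X$. Since the curves are in minimal position, we can isotope it, through homeomorphisms preserving $X$, to a homeomorphism $\phi$ with $\phi(D)=D'$. During the isotopy each point of $\partial X$ \emph{slides} along $\partial X$ to its image under $\phi$.

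The arcs of $(\partial D\cup\partial D')\cap X$ are disjoint and essential in $X$. Each class of parallel arcs spans a rectangle, which we call a \emph{band}. A band meets $\partial X$ in two intervals, its \emph{ends}. Each arc of $\partial D\cap X$ is isotopic to its image, so the two lie in the same band, and the endpoints of the arc slide within the ends of that band.

\p{The disk $D$ crosses $X$ in strips.} No puncture of $D$ is fixed by $g$, and no support disk is contained in $D$, because $D\cap D'=\emptyset$. Also $D$ does not lie in a support disk, which would then have size at least $2k$. Thus $D\cap X$ is a nonempty union of unpunctured polygons. Suppose one of them had three or more sides on $\partial X$. In the universal cover of $X$, this polygon and its image would be disjoint and would meet the same three boundary lines, which is impossible in the plane. So each component of $D\cap X$ is a rectangle running along a band. We call it, and likewise its image, a \emph{strip}.

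\p{Feet slide in the same direction.} Let $A$ be a support disk and let $P$ be a component of $D\cap A$. Call the intervals of $P\cap\partial A$ the \emph{feet} of $P$. Each foot slides off itself, either clockwise or counterclockwise. We claim that all feet of $P$ slide the same way.

If not, then two consecutive feet slide toward each other. Let $J\subset\partial A$ be the interval between them, let $\beta$ be the side of $P$ joining the endpoints of $J$, and let $K\subset A$ be the disk bounded by $J\cup\beta$. Sliding preserves order, so $\phi(J)\subset J$. Since $\phi(\beta)$ is disjoint from $\beta$, we get $\phi(K)\subset K$. These two disks have the same number of punctures. Hence $\beta$ and $\phi(\beta)$ bound an unpunctured rectangle, whose other sides are the paths along which the endpoints of $\beta$ slide. This says that $g|A$ fixes the chord $\beta$, contrary to Lemma~\ref{chord}.

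\p{There is one band.} Suppose that $P$ has feet $I_1$ and $I_2$ in different ends. They slide the same way within their ends, so $I_1,\phi(I_1),I_2,\phi(I_2)$ occur in this cyclic order. Then $P$ meets $\phi(P)$, a contradiction. So all feet of $P$ lie in one end. As $D$ is connected, all strips lie in a single band, and they all move across it in the same direction, say to the right.

Let $A$ and $A'$ be the support disks at the ends of this band. Together they contain the $2k$ punctures of $D\cup D'$. So $A\neq A'$, both have size $k$, and they contain no other punctures.

\p{There is one strip.} Let $\Omega$ be a regular neighborhood of the union of $A$, $A'$, and the band. It is a disk, and $\Omega-(D\cup D')$ is an unpunctured pair of pants. Extend an end of the band to an arc with endpoints on $\partial\Omega$. The strips cut it into disjoint arcs in the pair of pants. These arcs are essential, because geodesics form no bigons.

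The leftmost strip belongs to $D$ and the rightmost belongs to $D'$. So one arc joins $\partial\Omega$ to $\partial D$ and another joins $\partial D'$ to $\partial\Omega$. An essential arc from $\partial D$ to itself would separate $\partial D'$ from $\partial\Omega$, so there is none. Similarly there is none from $\partial D'$ to itself. Thus the strips of $D$ and $D'$ alternate, and $\phi$ takes each strip of $D$ to the next strip. If some $P$ had two feet, they would again alternate with their images. So each $P$ has one foot, and $D$ has one strip.

\p{The half-twists.} Now $A\cap D$ and $A\cap D'=\phi(A\cap D)$ are single disks, and they share the punctures of $A$ equally. The chords that cut them off are parallel. After a further isotopy across the rectangle between these chords, $\phi$ exchanges the two sides of one chord, and each endpoint of that chord has slid exactly to the other endpoint. So $g|A$ collapses to a half-twist. The same holds for $A'$. Motion to the right across the band is clockwise on one of $\partial A$, $\partial A'$ and counterclockwise on the other, so the signs are opposite.
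\end{proof}

\section{Proof of Main Theorem~\ref{main1}}\label{braids}

Fix $n\geq4$. Call a subgroup $\Gamma<B_n$ \emph{admissible} if it contains $N$ and a finite index subgroup of $B_n'$. We prove the theorem for each homomorphism $\rho:\Gamma\to B_m$ with $\Gamma$ admissible and $\rho(N)\neq1$. The extra generality is needed for the induction in Section~\ref{outer}.

\p{Setup.} When $g\in\Gamma$ acts on objects in $D_m$ we often omit $\rho$; thus $R(g)$ means $R(\rho(g))$. Arcs in $D_n$ are \emph{adjacent} if they share one endpoint and are otherwise disjoint. Let $\cA$ be the set of all $H_eH_f^{-1}$ with $e$ and $f$ disjoint. Let $k\geq2$ be the largest size of a support disk of an element of $\rho(\cA)$.

By admissibility there is a $j>0$ so that
\[ s_e=\big(H_e^{\,n(n-1)}z^{-1}\big)^j \]
lies in $\Gamma$ for every arc $e$. We are free to replace $j$ by a multiple. Put $R(e)=R(s_e)$. If $e$ and $f$ are disjoint, then $s_es_f^{-1}$ is a power of $H_eH_f^{-1}$. By Fact~\ref{commute},
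\begin{equation}\label{union}
R(H_eH_f^{-1})\subset R(e)\cup R(f),
\end{equation}
and the right side is a multicurve.

\subsection{Four strands}\label{four}

Let $e_1,e_2,e_3$ be a chain of arcs, let $\Delta$ be its regular neighborhood, and write $H_i$ and $s_i$ for $H_{e_i}$ and $s_{e_i}$. Put $\delta=H_1H_2H_3$ and $e_4=\delta(e_3)$. Then $e_1,\dots,e_4$ are the sides of a \emph{square}, and $\delta$ rotates it by a quarter turn. Set
\[ a=H_1H_3^{-1},\qquad b=H_4H_2^{-1},\qquad F_\Delta=\langle a,b\rangle. \]
The diagonal $H_2^{-1}(e_1)$ is fixed by $\delta^2$, so it equals $H_4^{-1}(e_3)$. Hence
\[ b(e_1)=e_3,\qquad a(e_2)=e_4,\qquad ab=H_1bH_1^{-1}\in\cA. \]
In particular $F_\Delta$ is normalized by $\delta$ and $H_1$. So it is the subgroup $N$ of the four-strand braid group of $\Delta$, and it depends only on $\Delta$. Since each $s_e$ with $e\subset\Delta$ normalizes $F_\Delta$, a power of $s_e$ fixes each curve of $R(F_\Delta)$.

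\begin{lem}\label{moved}
If $D$ is a support disk of $a$, then $b(D)$ is disjoint from $D$. The same holds with $a$ and $b$ exchanged.
\end{lem}

\begin{proof}
The second statement follows from the first by rotating the square. If $D$ is proper, then by \eqref{union} either $D\in R(e_1)$ and $b(D)\in R(e_3)$, or $D\in R(e_3)$ and $b^{-1}(D)\in R(e_1)$. So $D$ does not cross $b(D)$. It remains to rule out $b(D)=D$, which includes the case $D=D_m$.

If $b(D)=D$, then $F_\Delta$ preserves $D$, and we may assume that $s_1,\dots,s_4$ do too. Restricting all of these braids to $D$, we may assume that $D=D_m$. Then $\hat a\neq1$, and by Lemma~\ref{chord} no nonzero power of $a$ fixes a chord. Let $\cC$ be the set of outermost disks of $R(s_1)$.

Suppose that $s_1/\cC$ is periodic. After passing to a power, $s_1$ is a central element times a braid supported in $\cC$. Then $s_3=bs_1b^{-1}$ is the same central element times a braid supported in $b(\cC)$. So $s_1s_3^{-1}$ is supported in the outermost disks of the multicurve $R(s_1)\cup R(s_3)$, and it fixes a chord. This is a contradiction.

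Suppose that $s_1/\cC$ is pseudo-Anosov. Each curve of $R(s_3)$ has finite $s_1$-orbit, so it lies in a disk of $\cC$. The same holds with $s_1$ and $s_3$ exchanged, and hence $b(\cC)=\cC$. Also $a(\cC)=\cC$, since $a$ commutes with $s_1$. The braid $a/\cC$ is nontrivial and commutes with a pseudo-Anosov braid. It has exponent sum zero, since $s_1/\cC$ and $s_3/\cC$ are conjugate. So it is pseudo-Anosov. Thus $\cC\subset R(F_\Delta)$, and we may assume that $s_2$ and $s_4$ preserve $\cC$. We now collapse $\cC$.

The element $b$ conjugates $s_1$ to the commuting element $s_3$, so it preserves the pair of invariant laminations of $s_1$. If it fixed each of them, then $s_1$ and $s_3$ would have the same attracting lamination and dilatation, and $a$ would be periodic. So $b$ exchanges them, and is therefore a nontrivial periodic braid. But a power of $b$ equals $s_4s_2^{-1}=as_2a^{-1}s_2^{-1}$, so $b$ has exponent sum zero. This is a contradiction.
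\end{proof}

In particular, the support disks of elements of $\cA$ are proper. If $h$ is a cabling and $e$ is an arc, we write $h(e)$ for the subdisk bounded by the image of the curve surrounding $e$. It contains two cables.

\begin{prop}\label{square}
Let $D$ be a support disk of $a$ of size $k$. There is a cabling $h:\Delta^\circ\to D_m$, with cables of size $k/2$, so that:
\begin{enumerate}
\item $\rho(g)\circ h\simeq h\circ g$ for all $g\in F_\Delta$;
\item $D$ is $h(e_1)$ or $h(e_3)$;
\item for each arc $e\subset\Delta$, the curve $h(e)$ lies in $R(e)$, and every other curve of $R(e)$ can be isotoped off the image of $h$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $D^*=b(D)$ if $D\in R(e_1)$, and $D^*=b^{-1}(D)$ otherwise. Then $D^*\in R(e_1)\cup R(e_3)$. By Lemma~\ref{moved} and Proposition~\ref{displace}, the disks $D$ and $D^*$ meet exactly two support disks $A$ and $A'$ of $b$, both of size $k$. The union
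\[ U=D\cup A\cup D^*\cup A' \]
is an annulus, whose punctures lie in the four disks where consecutive terms overlap. These four disks will be the cables.

We may also apply Proposition~\ref{displace} to the braid $a$ and the disk $A$. So $A$ meets exactly two support disks of $a$. One is $D$. The other has size $k$, lies in the multicurve $R(e_1)\cup R(e_3)$, and shares punctures with $D^*$. So it is $D^*$. The same goes for $A'$. Therefore $a$ acts on $D$ and $D^*$ by opposite half-twists of cables, $b$ does the same on $A$ and $A'$, and all other support disks of $a$ and $b$ are disjoint from $U$.

Suppose that $U$ encircles a puncture $x$. The braid $(ab)^2$ carries each cable once around $U$, while $x$ stays inside. So in a pure power of $ab$, the puncture $x$ has nonzero linking number with each of the $2k$ punctures of $U$. All of these must then lie in one support disk of $ab$. Since $ab\in\cA$, this contradicts the choice of $k$.

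So there is a cabling $h$ taking $e_1,\dots,e_4$ to the four disks of $U$, with $h(e_1)=D$. It identifies the actions of $\rho(a)$ and $\rho(b)$ with $a^{\pm1}$ and $b^{\pm1}$. The half turn of the square inverts both $a$ and $b$. The reflection preserving $e_1$ and $e_3$ inverts $a$ and fixes $b$. After composing $h$ with these symmetries as needed, we have (1) and (2).

Since $F_\Delta$ contains a pseudo-Anosov map of $\Delta^\circ$, the essential boundary curves of the image of $h$ lie in $R(F_\Delta)$. So a power $s$ of $s_e$ preserves the image of $h$. By (1) and Fact~\ref{centralizer}, we have $\rho(s)\circ h\simeq h\circ s$. Thus $\rho(s)$ acts on the image of $h$ as a nonzero power of the twist about $h(e)$, which gives (3).
\end{proof}

\subsection{All strands}

We now pass from four strands to $n$.

\begin{prop}\label{all}
There is a cabling $h:D_n^\circ\to D_m$ with $\rho(g)\circ h\simeq h\circ g$ for all $g\in N$.
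\end{prop}

\begin{proof}
For $n=4$ this is Proposition~\ref{square}, so let $n\geq5$. Say that a disk $D\in R(e)$ is \emph{main} for $e$ if it has size $k$ and lies in $R(H_eH_f^{-1})$ for some $f$ disjoint from $e$. By the choice of $k$, it is then a support disk of $H_eH_f^{-1}$. Each disk $h(e)$ in Proposition~\ref{square} is main for $e$.

We first show that ``some $f$'' can be replaced by ``every $f$''. If $f'$ is disjoint from $e$, the support disks of $H_eH_{f'}^{-1}$ do not cross $D$, by \eqref{union}, and they are no larger than $D$. So this element fixes $D$. If $f'$ is also adjacent to $f$, then $H_fH_{f'}H_e^{-2}$ fixes both $e$ and $D$ and takes $f$ to $f'$. So $D\in R(H_eH_{f'}^{-1})$. Finally, the arcs disjoint from $e$ are connected under adjacency. To see this, say $H_e=\sigma_1$. The group generated by $\sigma_2\sigma_1^2\sigma_2,\sigma_3,\dots,\sigma_{n-1}$ is transitive on these arcs, and each generator takes the arc of $\sigma_{n-1}$ to itself or to an adjacent arc.

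So if $D$ is main for $e$, then Proposition~\ref{square} applies to every subdisk $\Delta$ of size four containing $e$. By (2) and (3), the resulting cabling has $h(e)=D$. Applying (3) again gives:
\begin{itemize}
\item[$(*)$] if $D$ is main for $e$ and $e'$ is adjacent to $e$, then exactly one disk of $R(e')$ crosses $D$, and it is main for $e'$.
\end{itemize}

Choose a chain $e_1,\dots,e_{n-1}$ so that $e_1$ has a main disk $M_1$. Let $M_{i+1}$ be the disk of $R(e_{i+1})$ crossing $M_i$. Let $\Delta_i$ be a neighborhood of $e_i\cup e_{i+1}\cup e_{i+2}$, and let $h_i$ be the cabling of $\Delta_i$ with $h_i(e_i)=M_i$. By $(*)$, it takes $e_{i+1}$ and $e_{i+2}$ to $M_{i+1}$ and $M_{i+2}$. For $l\geq i+2$ the disks $M_i$ and $M_l$ do not cross. They are distinct: for $l=i+2$ we see this from $h_i$, and for $l>i+2$ the disk $M_{i+1}$ crosses only one of them. So they are disjoint.

It follows that the $M_i$ form a chain of disks, and there is a cabling $h$, of either orientation, with $h(e_i)=M_i$. The orientations of $h_i$ and $h_{i+1}$ agree, since both can be read from the way that powers of $s_{e_{i+1}}$ twist $M_{i+2}$. We give $h$ this common orientation. Then $h$ restricts to $h_i$ on $\Delta_i^\circ$.

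Consider the generators $a$ and $b$ of $F_{\Delta_i}$. Each of their support disks lies in $R(e)$ for a side $e$ of the square, and each side is equal to, disjoint from, or adjacent to any given $e_l$. In the first two cases no disk of $R(e)$ crosses $M_l$. In the third case only $h(e)$ does, by $(*)$. So a support disk other than the four disks $h(e)$ crosses no $M_l$. Having size at most $k$, it lies in a cable of $h$ or outside the outer disk. Hence $\rho(g)\circ h\simeq h\circ g$ for all $g\in F_{\Delta_i}$.

It remains to see that the group $G$ generated by the $F_{\Delta_i}$ is $N$. Write $\sigma_l=H_{e_l}$. Since $G$ contains each $\sigma_l\sigma_{l+2}^{-1}$, we have $\sigma_l^{\pm1}\in G\sigma_{l'}^{\pm1}$ whenever $l\equiv l'\pmod 2$. Each $F_{\Delta_i}$ is normalized by generators of both parities. So $G$ is normal in $B_n$, and $G=N$.
\end{proof}

\subsection{Outer disks}\label{outer}

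We complete the proof by induction on $m$. Let $\cC$ be the set of outermost disks of $R(N)$. It is preserved by $\Gamma$, so we may form the homomorphism $\rho/\cC$.

Suppose that $\rho/\cC$ is nontrivial on $N$. Proposition~\ref{all}, applied to $\rho/\cC$, gives an $N$-equivariant cabling $h$ whose image is disjoint from the disks of $\cC$. Since $N$ contains a pseudo-Anosov braid, the essential boundary curves of this image lie in $R(N)$. So the outer disk of $h$ is $D_m$, and its cables are the disks of $\cC$ together with the remaining punctures. In particular $\Gamma$ preserves the image of $h$. By Fact~\ref{centralizer}, we have $\rho(g)\circ h\simeq h\circ g$ for all $g\in\Gamma$. This is the theorem, with $r=1$.

Suppose that $\rho/\cC$ is trivial on $N$. Then $\rho(N)$ is supported in the disks of $\cC$, and the stabilizer $\Gamma_C$ of each $C\in\cC$ is admissible. Consider the $\Gamma$-orbits of disks $C$ with $\rho(N)|C\neq1$; there is at least one. Choose a disk $C$ in each such orbit. Since $|C|<m$, induction applied to the restriction of $\Gamma_C$ to $C$ gives a family of cablings in $C$. We carry this family to the other disks $g(C)$ of the orbit by
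\[ h\longmapsto\rho(g)\circ h\circ g^{-1}. \]
The result does not depend on the choice of $g$, since $\Gamma_C$ permutes the original family. The union of these families is permuted by $\Gamma$ in the required way, and $\rho(N)$ is supported in its outer disks. This proves Main Theorem~\ref{main1}. \qed

\section{Injections that are not geometric}\label{exotic}

In this section we prove Main Theorem~\ref{main2}.

\p{Moves.} Consider homomorphisms $\rho$ from finite index subgroups of $\Mod(S)$ to groups $\Mod(\Sigma)$, where $\Sigma$ is a connected hyperbolic surface, possibly with punctures. We identify two of them if, on a smaller finite index subgroup, they differ by a homeomorphism of the targets. There are four \emph{moves}:
\begin{itemize}
\item[(L)] lift to a finite unbranched cover of $\Sigma$;
\item[(F)] fill in some punctures of $\Sigma$;
\item[(Q)] pass to $\Sigma/G$, punctured at the branch values, where $G<\Mod(\Sigma)$ is a finite group commuting with the image of $\rho$ \cite{BH};
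\item[(R)] restrict to a proper invariant essential subsurface.
\end{itemize}
We say that $\rho$ is \emph{induced by coverings} if it arises from the identity of $\Mod(S)$ by finitely many moves. Lifting to a branched cover is (L) followed by (F). The other familiar constructions, such as inclusion of subsurfaces, doubling, and cabling, assemble such pieces into a reducible homomorphism.

\p{Holomorphic families.} We use the following standard results.

\begin{fact}\label{families}
Let $X$ be a smooth quasi-projective variety, and let $\Phi:\widetilde X\to\T(\Sigma)$ be a nonconstant holomorphic map, equivariant for $\rho:\pi_1(X)\to\Mod(\Sigma)$. Then:
\begin{enumerate}
\item $\rho$ is irreducible (see \cite[Theorem 1.2]{DS});
\item $\Phi$ is the only $\rho$-equivariant holomorphic map \cite{IS};
\item $\rho$ takes a power of each positive loop around a divisor at infinity to a product of positive twists about disjoint curves.
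\end{enumerate}
\end{fact}

Statement (2) is proved in \cite{IS} for curves $X$, and follows in general by restricting to curves. Statement (3) is stable reduction together with the Picard--Lefschetz formula.

\subsection{The examples}

A point of $\T(S_{1,2})$ determines a lattice $\Z+\tau\Z$, an elliptic curve $E=\C/(\Z+\tau\Z)$, and a complex number $w$ not in the lattice. We write $E[d]$ for the $d$-torsion of $E$ and $\zeta$ for the coordinate on $\C$. The Birman exact sequence reads
\[ 1\to\pi_1(E-\{0\})\to\PMod(S_{1,2})\to\mathrm{SL}_2(\Z)\to1. \]

\p{The torus.} Puncture $E$ at
\[ \{0\}\cup\{y\in E:2y=w\}\cup\{y\in E:3y=w\}. \]
If $2y=3y=w$, then $y=0$ and $w=0$. So these are always $14$ distinct points. They depend only on $(E;0,w)$, and so we get a holomorphic map $\Phi:\T(S_{1,2})\to\T(S_{1,14})$ that is equivariant for a homomorphism $\rho$ defined on all of $\PMod(S_{1,2})$.

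An element of the kernel of $\rho$ acts trivially on $H_1(E)$, so it is a loop $w(t)$ in $E-\{0\}$. It fixes the $14$ punctures, so it lifts to a loop $y(t)$ in $E-E[2]$ with $2y(t)=w(t)$. Fill in the nine thirds of $w$, and translate by $-y(t)$. The punctures are now the fixed set $E[2]$ and the moving point $-y(t)$. Point-pushing is injective, so the loop is trivial. Thus $\rho$ is injective.

\p{The sphere.} Put $y=w/12$, and puncture the sphere $E/\pm$ at the images of
\[ E[4],\qquad y,\qquad 3y. \]
Any coincidence would force $12y=0$ in $E$, so there are $10+1+1$ distinct punctures. We get a holomorphic map $\Phi:\T(S_{1,2})\to\T(S_{0,12})$. It is equivariant for the finite index subgroup that fixes $y\in E$ and each point of $E[4]$. This subgroup fixes all punctures, so we may take its target to be $B_{11}/Z$.

An element of the kernel acts trivially on the sphere punctured at the image of $E[2]$. So its image in $\mathrm{SL}_2(\Z)$ is $\pm I$, and is $I$ because it fixes $E[4]$. It is therefore a loop $y(t)$ in $E-E[12]$. After filling in the image of $y$, it acts by pushing the image of $3y$ around $(E-E[4])/\pm$. The map $y\mapsto\pm3y$ from $E-E[12]$ to this surface is a covering, so the loop is trivial.

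Both injections are irreducible by Fact~\ref{families}.

\subsection{Velocities}

Let $(\Phi,\rho)$ be one of the two examples, and suppose that $\rho$ is reached from the identity by a sequence of moves through $\rho_0,\dots,\rho_l$. Each $\rho_i$ has infinite image.

\p{Holomorphic maps.} We claim that each $\rho_i$ is induced by a holomorphic map $\Phi_i:\T(S_{1,2})\to\T(\Sigma_i)$. For (L) we compose $\Phi_i$ with an isometric embedding of Teichm\"uller spaces, and for (F) with a forgetful map. For (Q), Fact~\ref{families}(2) shows that $\Phi_i$ lands in the fixed set of $G$, which is an isometric copy of $\T(\Sigma_{i+1})$. The move (R) cannot occur, by Fact~\ref{families}(1). The final identification of $\rho_l$ with $\rho$ preserves orientation, by Fact~\ref{families}(3), since $\rho$ is nontrivial on powers of twists. So $\Phi_l=\Phi$.

\p{Quadratic differentials.} Through each point of $\T(S_{1,2})$ passes the Teichm\"uller geodesic of $q_0=d\zeta^2$, along which $E$ is stretched by real affine maps. These maps respect the punctures in both examples, so $\Phi$ is an isometry on this geodesic. No move increases the Teichm\"uller distance. Hence every $\Phi_i$ is an isometry on it.

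Let $Y_i$ be the image of the given point under $\Phi_i$, and let $q_i$ be the quadratic differential on $Y_i$ of the image geodesic. By Teichm\"uller's uniqueness theorem we can scale these so that $q_{i+1}$ is the pullback of $q_i$ in case (L), equals $q_i$ in case (F), and pulls back to $q_i$ in case (Q).

Let $\widehat Y_i$ be the closed connected Riemann surface on which $\omega_i=\sqrt{q_i}$ is defined. It is the compactification of $Y_i$ if $q_i$ is a square, and a double cover of it otherwise. Call a point of $\widehat Y_i$ \emph{special} if it lies over a puncture of $Y_i$ or a zero of $q_i$. Special points exist because $Y_i$ is hyperbolic. Now fix $\tau$, and let $w$ vary in a small disk.

\begin{lem}\label{velocity}
The periods of $\omega_i$ over closed curves do not depend on $w$. There is a function $v$ on the set of special points so that
\[ \frac{d}{dw}\int_x^{x'}\omega_i=v(x')-v(x), \]
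and the values of $v$ lie in a three-term arithmetic progression.
\end{lem}

\begin{proof}
For $i=0$ the values are $0$ and $1$. In cases (L) and (F) there is a map $\widehat Y_{i+1}\to\widehat Y_i$ that pulls $\omega_i$ back to $\pm\omega_{i+1}$ and sends special points to special points. So the statement passes from $i$ to $i+1$.

In case (Q) there is instead a branched covering $\widehat Y_i\to\widehat Y_{i+1}$ that pulls $\omega_{i+1}$ back to $\pm\omega_i$. It is onto on rational homology, so the closed periods of $\omega_{i+1}$ are constant. Call the images of special points \emph{old}. The function $v$ is defined on the old points, with the same set of values up to sign.

Let $x_0$ be a special point that is not old. It lies over a branch value whose preimages are regular points of $q_i$. Such a branch value is a simple pole of $q_{i+1}$. So $\widehat Y_{i+1}$ is a double cover, and its deck involution $\iota$ fixes $x_0$. This involution negates $\omega_{i+1}$ and permutes the old points. It follows that $v$ extends to $x_0$, with
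\[ 2v(x_0)=v(x)+v(\iota x) \]
for every old point $x$. So the old values are symmetric about $v(x_0)$, and this center is the only value that can be added. If there are three old values, it is one of them. If there are at most two, we still have at most three values, in arithmetic progression.
\end{proof}

In both examples $\widehat Y_l=E$ and $\omega_l=c\,d\zeta$. The factor $c\neq0$ does not depend on $w$, since the closed periods do not. Up to this factor and a translation, the values of $v$ are
\[ \Big\{0,\ \frac13,\ \frac12\Big\}\qquad\text{or}\qquad\Big\{0,\ \pm\frac1{12},\ \pm\frac14\Big\}. \]
Both contradict Lemma~\ref{velocity}. This proves Main Theorem~\ref{main2}. \qed

\p{Remark.} The target can be made closed. On a finite index subgroup, lift the first example to a double cover branched over the $14$ punctures. By Birman--Hilden theory this is an injection into $\Mod(S_{8,0})$. It is not induced by coverings, since one move (Q) returns us to the first example.

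\section{Injections are holomorphic}\label{holo}

Main Theorem~\ref{main3} is a consequence of the following theorem. A \emph{curve group} is the orbifold fundamental group of a smooth algebraic curve with finitely many cone points.

\begin{thm}\label{dichotomy}
Let $X$ be a smooth connected quasi-projective variety, and let $\rho:\pi_1(X)\to\Mod(\Sigma)$ have sufficiently large image. Either $\rho$ is induced by a holomorphic or antiholomorphic map $\widetilde X\to\T(\Sigma)$, or its restriction to some finite index subgroup factors through a curve group.
\end{thm}

\begin{proof}[Proof of Main Theorem~\ref{main3}]
Choose a torsion free normal subgroup $\Gamma_0<\Gamma$ of finite index so that $\rho(\Gamma_0)$ acts trivially on $H_1(S';\Z/3)$. Cut $S'$ along the canonical reduction system of $\rho(\Gamma_0)$. Then $\Gamma_0$ preserves each piece and acts on it trivially or irreducibly \cite{Iv}. The intersection of the kernels of these actions is abelian and normal in $\Gamma_0$, hence trivial. Two nontrivial normal subgroups of $\Gamma_0$ are sufficiently large, so they cannot commute, and so they intersect nontrivially. Thus $\Gamma_0$ acts faithfully on some piece $\Sigma$, with sufficiently large image.

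Apply Theorem~\ref{dichotomy} to $X=\T(S)/\Gamma_0$. A finite index subgroup of $\Gamma_0$ contains $\Z^2$ and is not virtually abelian, so it does not embed in a curve group. We therefore get the desired map. If $\rho$ is irreducible, then the reduction system is empty because $\Gamma$ preserves it, and the map is $\Gamma$-equivariant by Fact~\ref{families}(2).
\end{proof}

\p{Setup.} We now prove Theorem~\ref{dichotomy}. Assume that the second alternative fails; in particular $\dim X\geq2$. By Fact~\ref{families}(2) we may pass to a finite cover. So we assume that the image of $\rho$ acts trivially on $H_1(\Sigma;\Z/3)$. It is then torsion free and consists of pure elements. Fix a smooth projective compactification $\overline X$ whose boundary has simple normal crossings. A \emph{meridian} is a small loop around a boundary component.

Recall that if a smooth quasi-projective variety maps to a curve with connected general fiber, then the image of the fundamental group of that fiber is normal, and the quotient is a curve group \cite{No,CKO}. So $\rho$ does not kill the fiber group of any such map on any finite cover of $X$.

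We use two further results. The first combines \cite[Theorem 1.2 and Corollary 1.3]{DM} with the existence theorem of \cite{DW}.

\begin{thm}[Daskalopoulos--Mese]\label{dm}
Give $X$ a complete K\"ahler metric of finite volume, and give $\T(\Sigma)$ the Weil--Petersson metric. If there is a $\rho$-equivariant map $\widetilde X\to\T(\Sigma)$ of finite energy, then there is a pluriharmonic one. If its real rank is at least $3$ somewhere, then it is holomorphic or antiholomorphic.
\end{thm}

\begin{thm}[Totaro {\cite[Theorem 2.1]{To}}]\label{totaro}
Suppose that a smooth projective variety has at least three disjoint, connected, nonzero effective divisors whose rational cohomology classes are proportional. Then they are rational multiples of fibers of a map to a curve with connected fibers.
\end{thm}

\subsection{Meridians}

The following argument is in the spirit of Nori's weak Lefschetz theorem \cite{No}.

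\begin{prop}\label{meridian}
The image of each meridian is a multitwist, possibly trivial.
\end{prop}

\begin{proof}
By the Lefschetz theorem for quasi-projective varieties \cite{GM}, a general surface section of $X$ has the same fundamental group and the same meridians. So we may assume $\dim X=2$.

Suppose that the image of some meridian is pseudo-Anosov on a subsurface $W$. Let $H<\pi_1(X)$ be the stabilizer of $W$ and of the pair of invariant laminations in $W$. By purity, $H$ acts on $W$ through an infinite cyclic group; let $\chi:H\to\Z$ be this action. Since the image of $\rho$ is sufficiently large, $H$ has infinite index.

We claim that $H$ is an intersection of finite index subgroups. Let $\varphi$ be a mapping class supported on $W$ that restricts to the given pseudo-Anosov map. For $g\in\rho(H)$, the commutator $[g,\varphi]$ is a multitwist about $\partial W$, so it commutes with $g$. A power of $g$ agrees on $W$ with a power of $\varphi$, and so commutes with $\varphi$. Hence $[g,\varphi]=1$. Thus $H$ is the preimage of the centralizer of $\varphi$, and the claim follows because $\Mod(\Sigma)$ is residually finite.

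\p{A compact curve.} Choose a tubular neighborhood $U_C$ of each boundary curve $C$. Call the components of the preimages of the sets $U_C\cap X$ in $\widetilde X$ \emph{cusps}. Each cusp $c$ has a meridian $\mu_c$, which is central in its stabilizer. If two cusps meet, then both meridians lie in both stabilizers. Let $\cS$ be the set of cusps with $\mu_c\in H$ and $\chi(\mu_c)\neq0$. By purity, the stabilizer of each $c\in\cS$ lies in $H$. There are finitely many $H$-orbits in $\cS$, since there are finitely many boundary curves and each meridian has finitely many pseudo-Anosov pieces.

So the cusps of $\cS$ project in $\widetilde X/H$ to finitely many copies of sets $U_C\cap X$, glued near crossing points. Take a connected component. It is obtained by deleting the boundary divisor from a neighborhood $U$ of a compact connected nodal curve $L$. Give the component of $L$ coming from $c$ the multiplicity $|\chi(\mu_c)|$.

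For a component $C$ of $L$ with meridian $\mu$, we have the relation
\[ (C\cdot C)\,\mu+\sum\mu'=0\quad\text{in }H_1(U_C\cap X), \]
where $\mu'$ runs over the meridians of the boundary branches crossing $C$. Such a branch belongs to $L$ exactly when $\chi(\mu')\neq0$. Applying $\chi$ and the triangle inequality gives $L\cdot C\geq0$.

\p{A fibration.} By the claim, the chosen component embeds in a finite cover $X_1$ of $X$ lying under $\widetilde X/H$. So $L$ is a nef divisor in a smooth compactification of $X_1$. In any larger finite cover under $\widetilde X/H$, the preimage of $L$ has a component of degree one, and hence is disconnected. Doing this twice, we find a cover $X_2$, and a smooth compactification of it, in which the pullback of $L$ has at least three connected components. One of them is a copy of $L$ with its neighborhood $U$.

These components are nef and disjoint, so their classes are proportional by the Hodge index theorem. By Theorem~\ref{totaro}, the curve $L$ is the support of a fiber of a map to a curve. So $U$ contains a general fiber, and the fiber group $K\lhd\pi_1(X_2)$ lies in $H$. Then $\rho(K)$ is normal in a sufficiently large group and fixes a projective lamination. So $\rho(K)=1$, contrary to our assumption.
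\end{proof}

\subsection{Finite energy}

Give $X$ a K\"ahler metric of Poincar\'e type. It is complete, has finite volume, and dominates a smooth metric on $\overline X$. Let $\overline\T$ be the Weil--Petersson completion of $\T(\Sigma)$. This is a $\mathrm{CAT}(0)$ space, and a geodesic with one endpoint in $\T(\Sigma)$ has its interior in $\T(\Sigma)$ \cite{DW}.

Cover $\overline X$ by finitely many small polydisks $V_i$, and choose a smooth partition of unity. The group $\pi_1(V_i\cap X)$ is generated by commuting meridians, so by Proposition~\ref{meridian} it fixes a point of $\overline\T$. Equivariantly choose such a point for each component of the preimage of each $V_i\cap X$. Let $u_0(x)$ be the barycenter of the points chosen for the components containing $x$, weighted by the partition of unity. By compactness of $\overline X$ these points are a bounded distance apart, so $u_0:\widetilde X\to\overline\T$ is Lipschitz.

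Let $u_1$ be any smooth equivariant map to $\T(\Sigma)$. Move $u_0$ toward $u_1$ along geodesics by a fraction $t:X\to(0,1)$. If $t$ and $dt$ decay fast enough, the result is a Lipschitz equivariant map to $\T(\Sigma)$, and so it has finite energy. Theorem~\ref{dm} now gives a pluriharmonic equivariant map $u:\widetilde X\to\T(\Sigma)$ of finite energy.

\subsection{Rank}

It remains to show that the maximal rank of $u$ is at least $3$. If it is at most $1$, then the image of $u$ lies in a geodesic \cite{Sa}. The image of $\rho$ then acts properly on an interval, which is impossible.

Suppose that the maximal rank is $2$; we adapt the argument for compact $X$ in \cite{CT}. Let $\bar u$ be the induced map from $X$ to the manifold $\T(\Sigma)/\rho(\pi_1X)$, and let $\Omega\subset X$ be the open set where it has rank $2$. Differentiating the equations $\nabla_{\bar\jmath}\,\partial_iu=0$ shows that the curvature tensor vanishes on $(\partial_iu,\partial_ju,\bar\partial_iu,\bar\partial_ju)$. Over $\Omega$ these vectors lie in the complexification of a real plane of negative curvature. So $\partial_iu$ and $\partial_ju$ are linearly dependent over $\C$. Hence the kernel of $du$ is a complex hyperplane, and the level sets of $\bar u$ in $\Omega$ are complex hypersurfaces.

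The set $\bar u(X-\Omega)$ has two-dimensional Hausdorff measure zero \cite[3.4.3]{Fe}. By the coarea formula \cite[3.2.22]{Fe}, the integral over $\bar u(\Omega)$ of the volumes of the level sets is bounded by the energy. So uncountably many level sets are nonempty closed complex hypersurfaces of $X$ of finite volume. By the theorems of Bishop \cite{Bi} and Chow, they are algebraic. The map $u$ is constant on lifts of their components, so $\rho$ kills the fundamental groups of these components.

There are countably many families of hypersurfaces in $\overline X$. So infinitely many of our components form a Zariski dense subset of one irreducible family. If two distinct general members of this family met in $X$, then so would all nearby pairs, and hence a Zariski open set of pairs. This is impossible, since our components are disjoint. So the general members are the fibers of a map from $X$ to a curve, and $\rho$ kills the fiber group. This contradiction proves Theorem~\ref{dichotomy}. \qed

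\section{Questions}\label{questions}

The examples of Section~\ref{exotic} use a single moving point $w$. With two independent points, punctures moving at different speeds would collide. This suggests that the phenomenon is confined to low complexity.

\begin{q}
Let $n\geq5$. Is every irreducible injection of a finite index subgroup of $B_n/Z$ into a mapping class group induced by coverings?
\end{q}

By Main Theorem~\ref{main3}, this is a question about algebraic families of curves. Benirschke and Serv\'an \cite{BS} have shown that isometric embeddings of Teichm\"uller spaces of dimension at least two are covering constructions, so the issue is with maps that contract.

\begin{q}
Is every irreducible injection of a finite index subgroup of $B_4/Z$ obtained by moves from a torus punctured at rational multiples of $w$ and their torsion translates?
\end{q}

The stabilizer of a cable in Main Theorem~\ref{main1} does not contain $N$, so the induction of Section~\ref{outer} stops at the cables.

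\begin{q}
Which finite index subgroups of $B_n$ arise as stabilizers of punctures under homomorphisms $B_n\to B_m$?
\end{q}

\end{document}
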